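\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\stmt}[2]{\vskip0.3cm\noindent{\bf #1}. {\sl #2}\vskip0.3cm}
\newcommand{\sg}{\mathrm{sg}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\dsc}{\mathrm{dsc}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\M}{{\cal M}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}

\begin{document}

\title{Exterior square root numbers and a branching law for unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Introduction}

\bigskip

Let $E/F$ be a quadratic extension of $p$-adic fields. The local Gross--Prasad conjecture and its variants say that certain branching problems have exactly one solution in each tempered $L$-packet, and that symplectic root numbers tell which one. Waldspurger's proof for special orthogonal groups [W4] rests on his formula [W3] for the root number of a pair in terms of twisted characters. Unitary groups were settled by Beuzart-Plessis [BP1] and by Gan and Ichino [GI]. The Galois twisted problems of [GGP2] were settled for odd $p$ by Le [L1], [L2]. In all these theorems the root number is that of a tensor product of two standard representations, or of its Asai twist. The same law is expected for other multiplicity free symplectic representations of $L$-groups, cf. [WZ], [BZSV]. Unitary groups have a further series of these, of unbounded rank, given by the exterior square. This paper proves the law for that series.

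Let $\sgn$ be the quadratic character of $F^\times$ attached to $E$. Fix a character $\mu$ of $E^\times$ extending it, a nontrivial character $\psi$ of $F$, and $\delta\in E^\times$ of trace zero. For a conjugate-dual representation $M$ of the Weil--Deligne group of $E$, put
$$\epsilon(M)=\epsilon(1/2,M,\psi_0),\qquad \psi_0(x)=\psi(\tr_{E/F}(\delta x)).$$
This is a sign, and $\epsilon(M'\oplus\bar M'^\vee)=1$ for every $M'$ ([GGP1] section 5). For a hermitian space $Y$, put $\sg(Y)=\sgn(\det Y)$. Let $\omega_Y$ be the Weil representation of $U(Y)$ attached to $\psi$, $\mu$ and the skew-hermitian space $\delta Y$, as in [GGP2].

Let $N=n_1+n_2$ with $n_1-n_2\in\{0,1\}$. Let $V_1,V_2$ be hermitian spaces of dimensions $n_1,n_2$, and put $V=V_1\oplus(-V_2)$. For a representation $\pi$ of $U(V)$, put
$$m_{V_1,V_2}(\pi)=\dim\Hom_{U(V_1)\times U(V_2)}(\pi,\omega_{V_1}\otimes{\bf 1}).$$
This is the unitary form of the Bump--Friedberg model. Write $(V_\natural,\mu_N)=(V_1,1)$ if $N$ is even, and $(V_\natural,\mu_N)=(V_2,\mu)$ if $N$ is odd.

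A tempered parameter is a conjugate-dual representation $\phi$ of dimension $N$ and sign $(-1)^{N-1}$, bounded on the Weil group. It has a packet $\Pi_\phi(V)$ on each of the two groups $U(V)$. Their members $\pi$ are labelled by the characters $\eta_\pi$ of the component group $A_\phi$. An orthogonal decomposition $\phi=\phi'\oplus\phi''$ defines an element $z_{\phi'}\in A_\phi$, acting by $-1$ on $\phi'$ and by $1$ on $\phi''$. Every element of $A_\phi$ has this form. For $N$ even the labels depend on a Whittaker datum, which is fixed in 7.6 independently of $\phi$.

\stmt{Theorem}{Assume $p$ odd and let $\phi$ be a tempered parameter.

(i) We have $\displaystyle\sum_{V_1,V_2}\ \sum_{\pi\in\Pi_\phi(V)}m_{V_1,V_2}(\pi)=1$.

(ii) The triple $(V_1,V_2,\pi)$ that contributes satisfies
$$\sg(V_\natural)=\epsilon(\wedge^2\phi\otimes\mu^{-1}),\qquad \sg(V_1)\sg(V_2)=\epsilon(\phi\otimes\mu_N^{-1}).$$

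(iii) For every orthogonal decomposition $\phi=\phi'\oplus\phi''$,
$$\eta_\pi(z_{\phi'})=\epsilon(\phi'\otimes\phi''\otimes\mu^{-1})\,\epsilon(\phi'\otimes\mu_N^{-1}).$$}

The exterior square occurs alone in the unitary form of the Jacquet--Shalika model. Let $N_S$ be the Siegel unipotent radical of $U(n,n)$. Its nondegenerate characters $\psi_Y$ are indexed by hermitian forms $Y$ of rank $n$. The stabilizer of $\psi_Y$ in $GL_n(E)$ is $U(Y)$.

\stmt{Corollary}{Assume $p$ odd and let $\phi$ be a tempered parameter of $U(n,n)$. There is exactly one pair $(Y,\sigma)$, with $\sigma$ in the packet of $\phi$ on $U(n,n)$, such that $\Hom_{U(Y)N_S}(\sigma,\omega_Y\otimes\psi_Y)\neq0$. This space is a line, and $\sg(Y)=\epsilon(\wedge^2\phi\otimes\mu^{-1})$. For one of the two Whittaker data, independent of $\phi$, we have $\eta_\sigma(z_{\phi'})=\epsilon(\phi'\otimes\phi''\otimes\mu^{-1})$.}

We also show that the invariant form of the theorem is given by integrating matrix coefficients (5.3). So the local factor of the expected Ichino--Ikeda formula is nonzero exactly on the distinguished representation.

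{\bf Remark.} Like [BP1] and [GI], the theorem uses the endoscopic classification for unitary groups [Mo], [KMSW], [AGIKMS]. It also uses Le's theorem for $U(Y)\subset GL(Y)$, recalled as 2.4(1). That input is the only reason for assuming $p$ odd. Non-tempered parameters are not considered.

The closest earlier results concern the same subgroups without the Weil representation. These are the unitary Friedberg--Jacquet and Shalika periods of [CG], [BPW], [LXZ], which occur only for special parameters. Here every packet contributes. For $n=1,2$ the model of the corollary is related by exceptional isogenies to Whittaker and Bessel models. I know of no earlier result in general rank.

The proof uses the two local trace formulas of Waldspurger's method, one for multiplicities and one for root numbers, but it does not evaluate their geometric sides. A function on tempered parameters defines a linear form on stable quasi-characters. Suppose that this form vanishes on the regular elliptic set, and obeys a certain bound under contraction towards singular classes. Then the function is determined by its values on non-discrete parameters (7.1). The bound comes down to a count of dimensions. For suitable signed sums of multiplicities, the vanishing comes from a sign-reversing involution. No Weil index and no normalizing constant has to be computed. The use of homogeneity to remove germs goes back to [W2] and [BP2]. Trace formulas with a Weil representation appear in [L1], [L2]. Our spectral arguments adapt those of [BP2] and [SV].

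The exterior square enters as follows. The involution $g\mapsto{}^t\bar g^{-1}$ of $GL_N(E)$ acts on the line spanned by the Bump--Friedberg integral. Its eigenvalue is essentially $\epsilon(\phi\otimes\chi')\epsilon(\wedge^2\phi\otimes\chi'')$, for two characters which can be chosen freely. We keep $\chi''$ fixed and let $\chi'$ become very ramified. The first factor then stops depending on $\phi$, while oscillation kills the regular elliptic terms of the twisted trace formula.

Sections 1 and 2 fix notation and introduce the models. Section 3 contains the geometric part of the trace formula, and section 4 the estimates. Section 5 studies the integrals of matrix coefficients and relates them to $\epsilon$ factors. Section 6 contains the spectral part. The theorem is proved in section 7.

\section{Notation, twisted spaces}

\subsection{General notation}

Algebraic groups are identified with their groups of $F$-points. For a reductive group $G$, we write $\Xi$ for Harish-Chandra's function, $\sigma\geq1$ for a logarithmic norm, and ${\cal C}(G)$ for the Schwartz space. For an open compact subgroup $K$, let $e_K$ be its idempotent. For $d$ large we have, by [W1],
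$$\int_K\Xi(gkg')dk\ll\Xi(g)\Xi(g'),\qquad \int_G\Xi^2\sigma^{-d}<\infty,$$
$$\Xi(g)^{-2}\ll\mathrm{vol}(KgK)\ll\Xi(g)^{-2}\sigma(g)^d.$$
The first inequality is the doubling principle.

A {\it family} is a set of representations $\pi_\lambda=\mathrm{Ind}_P^G(\tau_\lambda)$, where $\tau$ is square integrable and $\lambda$ runs over the unitary unramified characters of the Levi factor. The Plancherel theorem [W1] identifies ${\cal C}(G)$ with the smooth fields of smooth finite rank operators on the families which vanish on almost all families and are compatible with normalized intertwining operators.

We use two kinds of twisted spaces $\tilde G=G\theta$. In the first, $G$ is a unitary group and $\theta=1$. In the second, $G=GL_N(E)/\Lambda$ and $\theta(g)={}^t\bar g^{-1}$, where $\Lambda$ is generated by the square of a uniformizer $\varpi$ of $F$. In both cases the centre of $G$ is compact. We put $f^g(\gamma)=f(g^{-1}\gamma g)$ and $(f,e)=\int fe$. Scalar products are written $\langle\ ,\ \rangle$.

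\subsection{Very cuspidal functions}

A function $f\in C_c^\infty(\tilde G)$ is {\it very cuspidal} if $\int_Uf(\gamma u)du=0$ for every proper twisted parabolic $\tilde MU$ and every $\gamma\in\tilde M$. A {\it quasi-character} is an invariant function which, near each semisimple $x$, is a combination of Fourier transforms of nilpotent orbits of $\fg_x$, cf. [W3] 1.6. For quasi-characters, compactness of the support is meant modulo conjugation. Both notions make sense on a Lie algebra $\fg$. If its centre is anisotropic, we have by [W2] section 6 and [BP2] 5.5, 5.6:

(1) for $\xi$ very cuspidal and $\xi'\in C_c^\infty(\fg)$, the integral $\int_G(\xi^g,\xi')dg$ converges absolutely and equals $(\Theta_\xi,\xi')$, where $\Theta_\xi$ is a compactly supported quasi-character; every such quasi-character is some $\Theta_\xi$.

One may multiply $\xi$ and $\Theta_\xi$ by the characteristic function of an invariant open and closed set. On $\tilde G$ we define $\Theta_f(e)=\int_G(f^g,e)dg$. By 4.1 this is a tempered invariant distribution.

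Let $x\in\tilde G$ be semisimple and elliptic, and let $\xi$ be very cuspidal on $\fg_x$, supported in a small invariant neighbourhood of $0$. The centralizer $Z_G(x)$ is $G_x$, or is generated by $G_x$ and $\varpi$. Choose $\rho\in C_c^\infty(G)$ of integral $[Z_G(x):G_x]^{-1}$. For $X$ in the neighbourhood, put
$$f(g^{-1}xe^Xg)=\int_{Z_G(x)}\rho(zg)\xi(zXz^{-1})dz,$$
and put $f=0$ elsewhere. We call $f$ a {\it lift} of $\xi$.

\stmt{Lemma}{The lift $f$ is very cuspidal. The distribution $\Theta_f$ is the invariant function, supported near the class of $x$, such that $\Theta_f(xe^X)=\Theta_\xi(X)$.}

Proof. It suffices to test cuspidality at a regular $\gamma\in\tilde M$. We must then show $\int_Uf^g(u^{-1}\gamma u)du=0$ for all $g$, and we may assume $\gamma=xe^X$. The split centre of $\tilde M$ lies in $G_x$ and is not central there. So $U\cap G_x$ is the unipotent radical of a proper parabolic subgroup of $G_x$. Each function $X\mapsto f^{g}(xe^X)$ is a finite combination of conjugates of $\xi$, so the integral over each coset of $U\cap G_x$ vanishes.

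For a test function $e$, the integral $\int_G(f^g,e)dg$ is a constant times $\int_G\int\xi(X)e(gxe^Xg^{-1})dX\,dg$. Here $g$ stays in a compact set modulo $G_x$. Integrating first over $G_x$ and using (1) gives the second assertion. $\square$

\section{Unitary groups and the twisted group $GL_N$}

\subsection{Tempered parameters}

Put $\dsc(V)=\sgn((-1)^{N(N-1)/2}\det V)$. For $V=V_1\oplus(-V_2)$ this equals $\sg(V_1)\sg(V_2)$. Let $U_N$ be the quasi-split group $U(V)$ with $\dsc(V)=1$. The set $\Phi(U_N)$ of tempered parameters is a disjoint union of compact components, and its isolated points are the discrete parameters. The central character $\zeta_\phi$ satisfies $\det\phi(x)=\zeta_\phi(x/\bar x)$. The labels satisfy $\eta_\pi(z_\phi)=\dsc(V)$. We use the following facts from [Mo], [KMSW], [AGIKMS].

(1) If $\phi=\tau\oplus\phi_0\oplus\bar\tau^\vee$, the packet of $\phi$ consists of the summands of the $\tau\rtimes\pi_0$, for $\pi_0$ in the packet of $\phi_0$. Each occurs once. For compatible Whittaker data, $\eta_\pi$ restricts to $\eta_{\pi_0}$.

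(2) The sum $S_\phi$ of the characters of the packet on $U_N$ is stable. A test function killed by all $S_\phi$ has zero stable orbital integrals. The restrictions to the elliptic set of the $S_\phi$ are linearly independent for discrete $\phi$, and zero for the others. Each packet has one generic member for each Whittaker datum.

(3) Let $U=U_{N'}\times U_{N''}$, with $N'+N''=N$. After twisting by powers of $\mu$, identify $\Phi(U)$ with the set of pairs $(\phi',\phi'')$ of sign $(-1)^{N-1}$. For $\phi=\phi'\oplus\phi''$,
$$\sum_{\pi\in\Pi_\phi(V)}\eta_\pi(z_{\phi'})\Theta_\pi=\dsc(V)^{N-1}\,\mathrm{Tr}_V(S_{\phi',\phi''}).$$
Here $D(\gamma)^{1/2}\mathrm{Tr}_V(S)(\gamma)=\sum_{\gamma'}\Delta(\gamma',\gamma)D(\gamma')^{1/2}S(\gamma')$, and $D$ denotes Weyl discriminants.

(4) Let $\tau_\phi$ be the representation of $GL_N(E)/\Lambda$ with parameter $\phi$, and $\tilde\tau_\phi$ its Whittaker normalized extension. Its twisted character is $S_\phi\circ{\cal N}$, where ${\cal N}\gamma$ is the characteristic polynomial of $(-1)^{N-1}\gamma^2$.

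A stable semisimple class $x=(x',x'')$ of $U$ is a pair of characteristic polynomials. The elliptic classes form a compact set. Let $x$ be elliptic. Each eigenvalue $\lambda$, taken up to conjugacy over $E$, generates a field $E_\lambda$. This field has an involution extending that of $E$ and inverting $\lambda$. Let $F_\lambda$ be the fixed field and $\sgn_\lambda$ the associated quadratic character. Let $m'_\lambda,m''_\lambda$ be the multiplicities of $\lambda$ in $x',x''$. The classes near $x$ are the $xe^X$, for $X$ near $0$ in the quasi-split algebra
$$\fu_x=\bigoplus_\lambda\ \fu(m'_\lambda)_{F_\lambda}\oplus\fu(m''_\lambda)_{F_\lambda}.$$
We need the following properties of the transfer factors, cf. [BP1] and [LS].

(5) $\Delta(\gamma',\gamma)$ is a function of $\gamma'$ times $\sg(V')$, where $V'\subset V$ is the subspace on which $\gamma$ has the eigenvalues of the first component of $\gamma'$. Near $x$, it is a constant times a product over $\lambda$ of Lie algebra transfer factors. The factor at $\lambda$ is unchanged when a scalar is added to its arguments. It is multiplied by $\sgn_\lambda(t)^{m'_\lambda m''_\lambda}$ when they are multiplied by $t\in F_\lambda^\times$.

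Transfer, including transfer to inner forms, commutes with the Fourier transform [W5]. It therefore sends stable quasi-characters to quasi-characters, on groups and on Lie algebras, cf. [W4].

\subsection{Functions on parameters as linear forms}

Let ${\cal Q}(U)$ be the space of compactly supported stable quasi-characters of $U$. We have:

(1) every $S\in{\cal Q}(U)$ equals $\int S_\phi\,d\hat S(\phi)$ for a unique finite measure $\hat S$, carried by finitely many components of $\Phi(U)$.

Indeed, by [BP2] 5.6 and 5.7, $S$ is an integral, over finitely many compact tori, of characters induced from elliptic tempered characters of Levi subgroups. By the trace Paley--Wiener theorem, in the form given in [A], the values of these characters on a test function can be prescribed independently. So the expansion is unique. Since $S$ kills every function killed by all the $S_\phi$, only the $S_\phi$ occur in it.

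For a locally constant function $u$ on $\Phi(U)$, we put $u(S)=\int u\,d\hat S$.

\subsection{Moderate functions and singular functions}

Let $x$ be an elliptic class of $U$, and $d(x)$ the number of positive roots of $\fu_x$. For $I\subset\{\pm1\}$ we decompose $\fu_x=\fz^I\oplus\fn^I$ as follows. An element of $\fz^I$ is zero at $\lambda\in I$, and is the same scalar on both summands at each $\lambda\notin I$. An element of $\fn^I$ has total trace zero at each $\lambda\notin I$.

Let $\beta\in C_c^\infty(\fz^I)$ be supported near $0$. Let $R$ be a compactly supported stable quasi-character on $\fn^I$, and let $t\in F^{\times2}$ be small. Define an element of ${\cal Q}(U)$, supported near $x$, by
$$[\beta,R,t]^I(xe^{Z+X})=\beta(Z)R(t^{-1}X).$$
We omit $I$ when $I=\{\pm1\}$.

We call $u$ {\it moderate} if, for every $x$ and every $R$,
$$(1)\qquad |u([\beta,R,t])|\ll\|\beta\|_1\,|t|^{d(x)},$$
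for all small $t$ and all $\beta$ supported in a neighbourhood of $0$ depending only on $x$ and $u$. We call $u$ {\it singular} if $u(S)=0$ whenever $S$ is supported in the regular elliptic set.

(2) If (1) holds for the functions $[\beta,R,t]^I$, for some $I$, then $u$ is moderate.

Indeed $\fn=(\fn\cap\fz^I)\oplus\fn^I$. So $R$ is a finite sum of products $\beta'\otimes R'$, and $[\beta,R,t]$ is the sum of the $[\beta\otimes\beta'(t^{-1}\cdot),R',t]^I$. The same argument, after writing $\beta$ as a sum of products with disjoint supports, gives:

(3) a product $u'(\phi')u''(\phi'')$ of moderate functions is moderate; it is singular if $u''$ is.

Multiplying $u$ by $\zeta_\phi(-1)$ amounts to translating $S$ by $-1$. This preserves both notions. Finally:

(4) the function $1$ on $\Phi(U_N)$ is moderate, and it is singular if $N\geq2$.

Indeed, by 2.1(2) and Rodier's theorem [R], $1(S)$ is the coefficient of a regular nilpotent orbit in the expansion of $S$ at the identity. The Fourier transform of that orbit is homogeneous of degree $-d(1)$.

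\subsection{Three models}

In each model, $H$ is the fixed group of an involution $\iota$ of $G$, and $\omega$ is an admissible unitary representation of $H$.

(U) $G=U(V)$, $H=U(V_1)\times U(V_2)$ and $\omega=\bar\omega_{V_1}$. Then $m_{V_1,V_2}(\pi)$ is the dimension of the coinvariants $(\pi\otimes\omega)_H$.

(Y) $G=GL(Y)$, $H=U(Y)$ and $\omega=\bar\omega_Y$. Write $m_Y(\tau)=\dim(\tau\otimes\omega)_H$. We use the following statement, for $\tau$ square integrable:

(1) $m_Y(\tau)=1$ if $\sg(Y)=\epsilon(\tau\otimes\bar\tau^\vee\otimes\mu^{-1})$, and $m_Y(\tau)=0$ otherwise.

This is the local conjecture of [GGP2] section 2, rewritten with $\psi_0$. It is proved in [L1] for $p$ odd.

(T) $\tilde G$ is the twisted space of $GL_N(E)/\Lambda$, and $\iota$ is conjugation by $\mathrm{diag}((-1)^{N-i})$. So $H=(GL_{n_1}(E)\times GL_{n_2}(E))/\Lambda$, and the last basis row vector $v_0$ lies in $E^{n_1}$. Let $\chi=(\chi_1,\chi_2)$ be a pair of conjugate-dual characters of $E^\times$. On ${\cal S}=C_c^\infty(E^{n_1})$, put
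$$(h\Phi)(v)=\chi_1(\det h_1)\chi_2(\det h_2)|\det h_1|_E^{1/2}\Phi(vh_1),$$
$$(\theta\Phi)(v)=\int\Phi(w)\psi(\tr_{E/F}(v\,{}^t\bar w))dw.$$
Let $\omega$ be the space of $\Lambda$-coinvariants of ${\cal S}$, with scalar product $\sum_{z\in\Lambda}\langle z\Phi,\Phi'\rangle$. It is a space of $\Lambda$-equivariant functions on $E^{n_1}-\{0\}$. It carries a representation $\tilde\omega$ of $\tilde H=H\theta$.

\subsection{The character of $\omega$}

Consider (U) or (T). Put $\lambda_0=1$ in case (U) and $\lambda_0=(-1)^N$ in case (T). Let $y\in\tilde H$ be semisimple and elliptic in $\tilde G$. In case (T), the eigenvalues of $y$ are by definition those of ${\cal N}y$. Let $a_\lambda,b_\lambda$ be the multiplicities of $\lambda$ in the two components of $y$. Then $G_y$ is a product of unitary groups over the $F_\lambda$, in $a_\lambda+b_\lambda$ variables. The subgroup $H_y$ is the product of the $U(a_\lambda)\times U(b_\lambda)$. Let $W_y$ be the $\lambda_0$-eigenspace of the first component. It has an invariant skew-hermitian form, which we can normalize so that:

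(1) near $0$, the descent to $\fh_y$ of the character of $\tilde\omega$ is the distribution
$$X\mapsto\kappa(y)\chi(e^X)\int_{W_y}\psi(\langle Xv,v\rangle)dv.$$

In case (U) we set $\chi=1$, and (1) is the usual description of the Weil character, cf. [T], [L2]. Write $V_1=W_y\oplus W'$. The integral is the character of $\bar\omega_{W_y}$ near $1$, and $\kappa(y)$ is the value at $y$ of the character of $\bar\omega_{W'}$. The same references give:

(2) in case (U), $\kappa(y)$ is $\sg(W')$ times a function of the characteristic polynomial of $y$ on $W'$.

In case (T), the operator $h\theta$ has kernel $\chi(h)|\det h_1|_E^{1/2}\psi(\tr_{E/F}(vh_1{}^t\bar w))$ on ${\cal S}$. Since $\Lambda$ consists of squares, the character of $\tilde\omega$ is twice the integral of this kernel over the diagonal. For $y=h\theta$, the radical of the quadratic form $\tr_{E/F}(vh_1{}^t\bar v)$ is $W_y$. Replace $y$ by $e^Xy$. On the sum of the other eigenspaces we get a nondegenerate Gauss integral, which is constant for $X$ small. On $W_y$ we get the form attached to $e^X-e^{-X}$, which a change of variable of Jacobian $1$ turns into the form attached to $2X$. This proves (1). It also shows that $\kappa(y)$ depends on $\chi$ only through the factor $\chi(h)$, and that the neighbourhood in (1) does not depend on $\chi$.

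\section{The geometric part of the trace formula}

\subsection{An integral on the Lie algebra}

We recall the Cartan decomposition of a symmetric pair $(G,H)$, from [BO]. There are a compact set $C$ and finitely many pairs $(P,A)$ such that $G=\bigcup HA^+C$. Here $A$ is maximal among the split tori inverted by $\iota$. The parabolic subgroup $P$ has Levi factor $M=Z_G(A)$ and is opposite to $\iota P$, so $HP$ is open. The cone $A^+$ consists of the $a$ such that $\mathrm{Ad}(a^{-1})$ does not expand the Lie algebra of $P$. Let $W$ be $V_1$, $Y$ or $W_y$, according as the pair is (U), (Y) or $(G_y,H_y)$. Then:

(1) there is an orthogonal decomposition $W=\oplus W_j$ such that $H\cap M$ maps onto $\prod U(W_j)$.

Let $y$ be as in 2.5. For $X=(X_1,X_2)\in\fh_y$, put $\ell(X)=\delta^{-1}(\tr X_1-\tr X_2)\in F$. For $c\in F$ and $\xi$ very cuspidal on $\fg_y$, put
$$J_{y,c}(\xi)=\int_{H_y\backslash G_y}\int_{W_y}\int_{\fh_y}\xi(g^{-1}Xg)\,\psi(c\ell(X)+\langle Xv,v\rangle)\,dX\,dv\,dg.$$
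The measure on $H_y$ corresponds to $dX$ under the exponential.

\stmt{Lemma}{The function of $g$ integrated here has compact support.}

Proof. After replacing $\xi$ by finitely many conjugates, we may take $g=a\in A^+$. The function $\xi(a^{-1}Xa)$ is invariant under a lattice of $\fh_y\cap\mathfrak m$ which does not depend on $a$. By (1), the map sending $v$ to the linear form $X\mapsto\langle Xv,v\rangle$ on $\fh_y\cap\mathfrak m$ is proper. So only the $v$ in a fixed compact set contribute.

If $a$ is large, there is a proper parabolic subgroup $LU'$, opposite to its image under $\iota$, such that $\mathrm{Ad}(a^{-1})$ expands $\fu'$ and contracts $\iota\fu'$ by a large factor. Write $X=X_L+Z+\iota Z$, with $X_L\in\mathfrak l$ and $Z\in\fu'$. On the support, $Z$ is very small. We may therefore drop $Z+\iota Z$ inside $\psi$, and drop $\iota Z$ inside $\xi$. The integral over $Z$ is then zero, since $\xi$ is very cuspidal. $\square$

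\subsection{Localization and homogeneity}

For $f$ very cuspidal on $\tilde G$, put
$$J(f)=\int_{H\backslash G}\tr\,\tilde\omega(f^g|_{\tilde H})\,dg.$$
Let $f$ be a lift of a function $\xi$ at an elliptic point $x$. Let $y$ run over the finitely many $H$-classes of $\tilde H$ contained in the class of $x$, and transport $\xi$ to each $\fg_y$. Assume that $\chi(e^X)=\psi(c\ell(X))$ on the neighbourhood in use. For a fixed $\chi$ we can shrink the neighbourhood and take $c=0$. Write $\fg_y=\fz^I\oplus\fn^I$ as in 2.3, with $I=\{\lambda_0\}$. Note that $\fz^I\subset\fh_y$.

\stmt{Proposition}{(i) We have
$$J(f)=[Z_G(x):G_x]^{-1}\sum_yD^{\tilde H}(y)\kappa(y)J_{y,c}(\xi).$$

(ii) Suppose $\xi(Z+X)=\beta(Z)\xi_0(t^{-1}X)$, with $t\in F^{\times2}$. Then
$$J_{y,c}(\xi)=\Big(\int\beta(Z)\psi(c\ell(Z))dZ\Big)\,|t|^{d^+(y)}J_{y,ct}(\xi_0),$$
where the last integral is formed with $\fh_y\cap\fn^I$. The integer $d^+(y)$ depends only on the $a_\lambda,b_\lambda$. It is at least the number $d(y)$ of positive roots of $G_y$.}

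Proof. The part of the support of $f^g$ lying in $\tilde H$ is contained in the disjoint union of small invariant neighbourhoods of the classes $y$. Apply Harish-Chandra's descent on $\tilde H$ and 2.5(1). The term of $y$ becomes $D^{\tilde H}(y)\kappa(y)$ times an integral over $Z_H(y)\backslash G$. Integrate first over $Z_H(y)\backslash Z_G(y)=H_y\backslash G_y$. This converges by Lemma 3.1 and gives $J_{y,c}(\xi)\int_{Z_G(y)}\rho(zg)dz$. The remaining integral is that of $\rho$. This proves (i).

For (ii), write $t=r^2$ and substitute $X\mapsto tX$, $v\mapsto r^{-1}v$. This gives the formula, with $d^+(y)=\dim(\fh_y\cap\fn^I)-a_{\lambda_0}$. Drop the index $\lambda$. The contribution of $\lambda_0$ to $d^+(y)-d(y)$ is
$$a^2+b^2-a-\tfrac12(a+b)(a+b-1)=\tfrac12(a-b)(a-b-1)\geq0.$$
That of any other eigenvalue is $[F_\lambda:F]$ times
$$a^2+b^2-1-\tfrac12(a+b)(a+b-1)=\tfrac12\big((a-b)^2+a+b\big)-1\geq0.\qquad\square$$

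\section{Estimates}

\subsection{Very cuspidal functions}

\stmt{Lemma}{Let $f$ be very cuspidal on $\tilde G$, and let $K$ be an open compact subgroup. There is $d$ such that, for $\gamma\in\tilde G$ and $e\in{\cal C}(G)$ bi-invariant under $K$,
$$\int_G|(f^g,\delta_\gamma*e)|\,dg\ll\Xi(\gamma)\sigma(\gamma)^d.$$
The implied constant is a continuous seminorm of $e$.}

Proof. We may take for $K$ a small principal congruence subgroup. Put $k(\gamma,g)=\int_Kf(g^{-1}\gamma k'g)dk'$. We first prove:

(1) there is $C_0$ such that $k(\gamma,g)=0$ when $\sigma(g)>C_0\sigma(\gamma)$.

By the Cartan decomposition of $G$, we may assume that $g=a$ lies in a positive chamber. Write $\gamma=g_0\theta_0$, where $\theta_0$ preserves this chamber and $K$, and put $L=\sigma(\gamma)$. Suppose the integrand is not identically zero. After moving $\gamma$ in $\gamma K$, the element $a^{-1}g_0\theta_0(a)$ is bounded. Comparing elementary divisors gives $\sigma(a^{-1}\theta_0(a))\ll L$.

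So, if $C_0$ is large, there is a proper $\theta_0$-stable parabolic subgroup $MU'$ such that $\mathrm{Ad}(a^{-1})$ expands $\fu'$ and contracts $\bar\fu'$ by at least $e^{C_1L}$, with $C_1$ as large as we wish. The matrix entries of $g_0$ in the positions of $\fu'$ are then $O(e^{-C_1L/2})$. Hence $\gamma K$ meets $\tilde M\bar U'$. Use the Iwahori decomposition of $K$ to write the elements of $\gamma K$ as $\bar u\tilde mu$, with $u\in U'\cap K$ and $\sigma(\bar u),\sigma(\tilde m)\ll L$.

The factor $a^{-1}\bar ua$ is very close to $1$ and can be dropped. Next, if $u\in U'$ and $f(a^{-1}\tilde mua)\neq0$, the same bound on entries forces $u\in K$. So the integral in $u$ extends to all of $U'$, and it vanishes. This proves (1).

Now bound $|f|$ by $\Xi$, average over $g\mapsto Kg$, and apply the doubling principle twice. By (1),
$$\int_G|k(\gamma,g)|dg\ll\Xi(\gamma)\int_{\sigma(g)\leq C_0\sigma(\gamma)}\Xi(g)^2dg\ll\Xi(\gamma)\sigma(\gamma)^d.$$
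Finally $(f^g,\delta_\gamma*e)=\int e(g')k(\gamma g',g)dg'$, and one more application of the doubling principle gives the lemma. $\square$

\subsection{Integrals of matrix coefficients}

\stmt{Lemma}{In each of the three models, for $u,u'\in\omega$ and every $d$,
$$\int_H\Xi^G(h)\sigma(h)^d|\langle\omega(h)u,u'\rangle|\,dh<\infty.$$}

Proof. Let $h$ lie in a maximal split torus of $H$. Let $x_i$, resp. $y_j$, be the logarithms of the absolute values of its eigenvalues on the first, resp. second, space. In a mixed model of $\omega$ the torus acts by unitary dilations, and each dilation by $t$ contributes $\min(|t|_E,|t|_E^{-1})^{1/2}$ to the coefficients. So, after multiplication by the volume of the double coset, the integrand is at most a polynomial times $e^{-c_0Q}$, with $c_0>0$. In case (Y), $Q=\sum|x_i|$. In cases (U) and (T),
$$Q=\sum_{i,j}|x_i-y_j|+\sum_i|x_i|-\sum_{i<j}|x_i-x_j|-\sum_{i<j}|y_i-y_j|.$$
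For $r>0$, let $k$ be the number of $x_i>r$ and $l$ the number of $y_j>r$. For $r<0$, count those $<r$. Then $Q$ is the integral over $r\in\mathbb R$ of
$$(k-l)(k-l-n_1+n_2)+k.$$
This integer is at least $1$ unless $k=l=0$. So $Q\geq\max(|x_i|,|y_j|)$. In case (T) this argument also applies to ${\cal S}$, before division by $\Lambda$. $\square$

\subsection{Growth of invariant forms}

The next argument is modelled on the case of trivial coefficients, cf. [KT].

\stmt{Lemma}{Consider (U) or (Y), and let $\pi$ be tempered of finite length. Then $(\pi\otimes\omega)_H$ is finite dimensional. For an $H$-invariant linear form $l$ on $\pi\otimes\omega$, and $d$ large,
$$\int_G\Xi(g)\sigma(g)^{-d}|l(\pi(g)v\otimes u)|\,dg<\infty.$$}

Proof. Since $\omega$ is admissible, $l(v\otimes u)=\langle u,Tv\rangle$ for an antilinear $H$-map $T:\pi\to\omega$. After replacing $v$ by finitely many translates, it suffices to study $g\in HA^+$. Let $K$ fix $v$. The vector $T\pi(a)v$ is fixed by $H\cap M\cap K$. By 3.1(1), it lies in a finite dimensional subspace ${\cal E}\subset\omega$ which depends neither on $a$ nor on $l$.

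Since $HP$ is open, there is an open compact $K'$ with the following property. Each $k\in K'$ is a product $h_kp_k$, where $h_k\in H$ fixes ${\cal E}$, and $a^{-1}p_ka\in K$ for all $a\in A^+$. Therefore
$$T\pi(a)v=T\pi(e_{K'})\pi(a)v.$$
Apply this to a finite set of generators $v$. We see that $T$ is determined by the map $\pi^{K'}\to\omega^{H\cap K'}$ which it induces. This proves finiteness.

We also get $\|T\pi(a)v\|\ll\Xi(a)$. Hence $|l(\pi(ha)v\otimes u)|\ll\Xi(a)w(h)$, where $w(h)$ is the sum of the $|\langle u,\omega(h)u'\rangle|$ over a basis $u'$ of ${\cal E}$. The integral $\int_H\Xi(hka)w(h)dh$ does not depend on $k\in K'$. By doubling and 4.2, it is $\ll\Xi(a)$. Next,
$$\mathrm{vol}(H\backslash HaK)\ll[K:K\cap aKa^{-1}]\ll\Xi(a)^{-2}\sigma(a)^{d_0}.$$
Also $\sigma(ha)\gg\sigma(a)$, because $\iota(ha)^{-1}ha=a^2$. So the integral is bounded by the sum of $\sigma(a)^{d_0-d}$ over a lattice. $\square$

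\section{Hermitian forms and $\epsilon$ factors}

\subsection{Frames}

For $\pi$ tempered, define a hermitian form on $\pi\otimes\omega$ by
$$\alpha(w,w')=\int_H\langle(\pi\otimes\omega)(h)w,w'\rangle dh.$$
By 4.2 it converges and varies smoothly in families. Let $\M(\pi)$ be the quotient of $\pi\otimes\omega$ by the radical of $\alpha$. It is a quotient of $(\pi\otimes\omega)_H$, and its dimension is lower semicontinuous in families.

For a smooth finite rank operator $B=\sum\langle\cdot,w'_j\rangle w_j$ on $\pi\otimes\omega$, put $B\alpha=\sum\alpha(\cdot,w'_j)w_j$. We call $B$ a {\it frame} if $B\alpha$ induces the identity of $\M(\pi)$.

\stmt{Lemma}{Let ${\cal F}$ be a finite set of families, on each of which $\dim\M$ is finite and constant. There are finitely many $e_i\in{\cal C}(G)$ and $u_i,u'_i\in\omega$ such that $\sum\pi(e_i)\otimes\langle\cdot,u'_i\rangle u_i$ is a frame for $\pi$ in ${\cal F}$, and is zero on the families not associated with those of ${\cal F}$.}

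Proof. Choose vectors giving a basis of $\M(\pi_{\lambda_0})$. Their Gram matrix is invertible near $\lambda_0$. Since the dimension is constant, they remain a basis there, and the inverse matrix defines a smooth frame. A convex combination of frames is a frame, and unitary intertwining operators carry frames to frames. So we may glue by a partition of unity, average over the normalized intertwining operators, and apply the Plancherel theorem. $\square$

\subsection{All invariant forms come from $\alpha$}

\stmt{Lemma}{Consider (U) or (Y). If $\dim\M$ is constant on a family, then $(\pi\otimes\omega)_H=\M(\pi)$ for every $\pi$ in this family.}

Proof. Take the frame $B$ of 5.1 for this family. Let $u\in\omega$, and let $e\in{\cal C}(G)$ be the component of $e_K$ on the family. Put
$$\Psi=e\otimes u-\sum_i\Big(\int_H\langle\omega(h)u,u'_i\rangle\,e_i*\delta_h*e\,dh\Big)\otimes u_i.$$
The seminorms of $e_K*\delta_h*e_K$ are $\ll\Xi(h)\sigma(h)^d$, so by 4.2 we have $\Psi\in{\cal C}(G)\otimes\omega$. For every tempered $\pi'$ and $v'\in\pi'$, the vector $\pi'(\Psi)v'$ lies in the radical of $\alpha$. By the Plancherel formula, it follows that
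$$\int_H\langle\Psi(hg),\omega(h)u'\rangle dh=0\qquad(g\in G,\ u'\in\omega).$$
Let $l$ and $T$ be as in 4.3, and let $v\in\pi^K$. Then
$$l\big((1-B\alpha)(v\otimes u)\big)=l(\pi(\Psi)v)=\int_G\langle\Psi(g),T\pi(g)v\rangle dg.$$
This converges absolutely by 4.3. It vanishes on integrating first over $H$. Since $1-B\alpha$ is the identity on the radical, $l$ factors through $\M(\pi)$. $\square$

In case (Y), $\alpha$ is unchanged by unramified twists. So $m_Y(\tau)=\dim\M(\tau)$ for $\tau$ square integrable.

\subsection{Induced representations}

\stmt{Proposition}{In case (U), $m_{V_1,V_2}(\pi)=\dim\M(\pi)$ for every tempered $\pi$, and this number is constant on families. For $\tau$ square integrable on $GL_k(E)$ and $\pi_0$ tempered,
$$(1)\qquad m_{V_1,V_2}(\tau\rtimes\pi_0)=\sum_Ym_Y(\tau)\,m_{V_1^0,V_2^0}(\pi_0).$$
The sum is over the $Y$ of dimension $k$ such that $V_1\simeq Y\oplus V_1^0$ and $V_2\simeq Y\oplus V_2^0$.}

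Proof. We argue by induction on $N$. Square integrable $\pi$ are covered by 5.2. Let $\Sigma$ be the right side of (1), and put $\pi_s=\tau|\det|^s\rtimes\pi_0$ for $s$ imaginary. We will show that $\dim\M(\pi_s)\geq\Sigma$ for all $s$, and that $\dim(\pi_s\otimes\omega)_H\leq\Sigma$ for generic $s$. By semicontinuity, $\dim\M(\pi_s)=\Sigma$ for all $s$. Then 5.2 gives the proposition.

The group $H$ has finitely many orbits on the isotropic subspaces $X$ of dimension $k$. Let $X_0$ be the radical of the form $\langle x,\iota x'\rangle$ on $X$. The orbit is open exactly when $X_0=0$. In that case $X$ is the graph of an isometry between copies of a space $Y$ in $V_1$ and in $V_2$. By Witt's theorem there is one open orbit for each $Y$ in (1). Its stabilizer is $H_X=U(Y)\times U(V_1^0)\times U(V_2^0)$, on which $\omega=\bar\omega_Y\otimes\bar\omega_{V_1^0}$.

Consider sections $\varphi$ of $\pi_s$ with compact support in the open orbits. For each of these orbits, send $\varphi\otimes u$ to
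$$\int_{H_X\backslash H}\varphi(h)\otimes\omega(h)u\,dh\ \in\ \M(\tau)\otimes\M(\pi_0).$$
The sum of these maps is surjective. Unfolding the scalar product of $\pi_s$ shows that $\alpha$ is the pull-back of the sum of the forms $\alpha$ of the Levi subgroup. This gives the lower bound.

Now suppose $X_0\neq0$. Let $P=MU'$ be the stabilizer of $X$, and let $R_1,R_2$ be the projections of $X_0$ to $V_1,V_2$. They are isotropic. Choose a cocharacter $z$ of $H$ which acts by $t$ on $R_1\oplus R_2$, by $t^{-1}$ on a dual space, and trivially on the orthogonal of these two. We can arrange that it fixes a complement of $X_0$ in $X$. Then $z$ has values in $H\cap P$, and its determinant on $X$ is nontrivial. Let $Q$ be the unipotent group on which $z$ has positive weights. We make two observations.

(2) For $v_1+v_2\in X_0$ and $c\in\delta F$, the element $x\mapsto x+c\langle x,v_1\rangle v_1-c\langle x,v_2\rangle v_2$ belongs to $H\cap U'$. The mixed model shows that the coinvariants of $\omega$ under these elements are the Weil representation of $R_1^\perp/R_1$. On this space $Q\cap H$ acts trivially and $z$ acts by a character.

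(3) $Q\cap P\cap H$ maps onto the image $Q_M$ of $Q\cap P$ in $M$.

To see (3), note that $Q_M$ is the unipotent radical attached to $X_0\subset X$ and to the image of $\iota X_0$ in $X^\perp/X$. These two subspaces are cut out by $\iota X^\perp$ and $\iota X$. So the Lie algebra of $Q_M$ lies in the image of $\mathfrak p\cap\iota\fu'$. If $Z$ belongs to this intersection and has positive weights, then $Z+\iota Z\in\fh$ has the same image.

By (2) and (3), the contribution of the orbit is a quotient of the tensor product of a Jacquet module of $\tau|\det|^s\otimes\pi_0$ with a space on which $z$ acts by a character. There $z(\varpi)$ has finitely many eigenvalues, and each varies with $s$. So the orbit contributes nothing for generic $s$. This gives the upper bound. $\square$

\subsection{Bump--Friedberg integrals}

Consider (T). In this paragraph we work before division by $\Lambda$. So $\alpha$ is defined on $\tau\otimes{\cal S}$ for every irreducible tempered $\tau$ of $GL_N(E)$, and it is the form of 5.1 when $\tau$ is trivial on $\Lambda$. Let $N_0$ be the upper unipotent subgroup and $P_0$ the stabilizer of $v_0$. For $W$ in the Whittaker model of $\tau$, put
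$$Z(s;W,\Phi)=\int_{N_0\cap H\backslash H}W(h)\,(h\Phi)(v_0)\,|\det h|_E^s\,dh.$$
This converges for $\mathrm{Re}(s)$ large, and is rational in $q^{-s}$, where $q$ is the order of the residue field of $E$. For all but finitely many values of $q^{-s}$, the space $(\tau|\det|^s\otimes{\cal S})_H$ has dimension at most $1$. See [Ma]; the proof, by the Bernstein--Zelevinsky filtration, is the same for every $\chi$.

\stmt{Lemma}{$Z$ is regular at $s=0$, and its value there is an isomorphism $\M(\tau)\to\mathbb C$.}

Proof. Normalize scalar products in the Kirillov model, which contains $C_c^\infty(N_0\backslash P_0,\psi)$. Take vectors in this subspace, and let $\Phi$ have integral $1$ and be concentrated near $v_0$. Then $Z$ becomes an integral over $N_0\cap H\backslash P_0\cap H$, which is not identically zero, and $\alpha$ becomes an integral over $P_0\cap H$. Neither depends on $\tau$. So for generic imaginary $s$, the form $\alpha$ of $\tau|\det|^s$ equals $c_0Z(s)\otimes\overline{Z(s)}$, where $c_0$ depends neither on $\tau$ nor on $s$.

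We claim that $c_0\neq0$. Take $\tau$ supercuspidal and trivial on $\Lambda$. The leading term of $Z$ at $0$ is a nonzero invariant form $l(v\otimes u)=\langle u,Tv\rangle$. By Schur orthogonality, $l(v\otimes u)\langle v',v'\rangle$ is a constant times
$$\int_{H\backslash G}\alpha\big(v\otimes u,\ \tau(g)v'\otimes T\tau(g)v'\big)dg.$$
So $\alpha\neq0$, and $c_0\neq0$ by continuity.

It follows that $Z$ is bounded on the imaginary axis, and the identity extends to $s=0$. $\square$

\subsection{The eigenvalue of $\theta$}

For $\phi\in\Phi(U_N)$, let $\Gamma_\chi(\phi)$ be the scalar by which $(\tilde\tau_\phi\otimes\tilde\omega)(\theta)$ acts on the line $\M(\tau_\phi)$. It is a fourth root of unity and is continuous in $\phi$, so it is locally constant. Put $\chi'=\chi_1$ if $N$ is odd and $\chi'=\chi_2$ if $N$ is even. Put $\chi''=\chi_1\chi_2$.

\stmt{Proposition}{The quotient $\Gamma_\chi(\phi)/\big(\epsilon(\phi\otimes\chi')\epsilon(\wedge^2\phi\otimes\chi'')\big)$ depends on $\phi$ only through $\zeta_\phi(-1)$.}

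The exact local functional equation is studied in [X]. This weak form is enough for us, and it has a short global proof of a familiar kind.

Proof. Choose a CM extension $k'/k$ with completion $E/F$ at a place $v$, such that the only roots of unity in $k'$ are $\pm1$. Extend $\chi_1,\chi_2$ to conjugate-dual Hecke characters which are unramified at all split places. This is possible because a character of $U_1(k)\backslash U_1(\mathbb A)$ can be prescribed on the maximal compact subgroup of the finite ad\`eles. Choose also an additive character unramified at all split places. This is possible because the inert primes generate the class group of $k$. Changing $\psi$ in the definition of (T) multiplies $\Gamma_\chi$ by a constant, so we may use the component at $v$ of this character.

Take a totally definite unitary group which is $U_N$ at $v$. Let $\Sigma$ be a finite set of non-split places outside which all data are unramified. We require it to contain $v$, the real places and one more finite place.

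Let $\Omega$ be a component of $\Phi(U_N)$, and let $\zeta$ be the value of $\zeta_\phi(-1)$ on it. By the trace Paley--Wiener theorem there is a function $f_v$ whose trace on an irreducible tempered $\pi$ is $1$ if $\pi$ is generic with parameter in $\Omega$, and $0$ otherwise. At the other finite places of $\Sigma$ take pseudo-coefficients of the Steinberg representations. Elsewhere take units. The product $f$ satisfies $f(1)>0$ and $f(-1)=\zeta f(1)$.

Apply the trace formula for the compact quotient, with an irreducible representation $\varrho$ at infinity such that $\varrho(-1)=\zeta$. Let its highest weight tend to infinity in a regular direction. After division by $\dim\varrho$, only the terms of $\pm1$ survive, and the limit is positive. So, for every large $\varrho$ in the sequence, some automorphic representation contributes. Its weight is regular, so its parameter is generic, and it is tempered by [C]. Its base change $\Pi$ is cuspidal because of the Steinberg component. The parameter $\phi$ of $\Pi_v$ lies in $\Omega$, and the components of $\Pi$ at $\Sigma'=\Sigma-\{v\}$ depend only on $\varrho$.

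By [BF], the global integral of $\Pi$ equals
$$Z_\Sigma(s;W,\Phi)\,L^\Sigma(\tfrac12+s,\Pi\otimes\chi')\,L^\Sigma(\tfrac12+2s,\Pi,\wedge^2\otimes\chi'').$$
By Poisson summation it is invariant under $(s,W,\Phi)\mapsto(-s,\theta W,\theta\Phi)$. The $L$-functions have their own functional equations. Let $\gamma_w(s)$ be the product of their two $\gamma$-factors at $w$. Dividing the two equations, we get
$$\frac{Z_v(-s;\theta W,\theta\Phi)}{\gamma_v(s)Z_v(s;W,\Phi)}=\frac{\gamma_{\Sigma'}(s)Z_{\Sigma'}(s;W,\Phi)}{Z_{\Sigma'}(-s;\theta W,\theta\Phi)}.$$
The meromorphic continuation of the archimedean integrals follows here from that of the other terms. The right side depends only on $\varrho$. By [S], $\gamma_v$ is the Artin factor. So, at $s=0$, the left side is the quotient in the statement, times a constant and a power of $\det\phi(\delta)=\zeta$. For two components with the same $\zeta$ we can use the same $\varrho$. $\square$

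\section{The spectral part of the trace formula}

\subsection{Statement}

Consider (U) or (T), and let $f$ be very cuspidal. Let ${\cal F}$ be a finite set of families, containing those which occur in the Plancherel expansion of $g\mapsto f(\theta g)$ into matrix coefficients.

\stmt{Theorem}{The integral $J(f)$ converges absolutely. There is $e\in{\cal C}(\tilde G)$ such that $J(f)=\Theta_f(e)$, and such that $\tr\,\tilde\pi(e)$ is the trace of $\theta$ on $\M(\pi)$ whenever $\pi$ is a summand of a member of ${\cal F}$.}

That trace is $m_{V_1,V_2}(\pi)$ in case (U), and $\Gamma_\chi(\phi)$ for $\tilde\pi=\tilde\tau_\phi$ in case (T). Suppose that $\Theta_f$ is an integral of characters over finitely many families. We may enlarge ${\cal F}$ to contain them. The theorem then says that $J(f)$ is the same integral, with each character replaced by the corresponding trace.

\subsection{Proof}

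By 5.3 and 5.4, Lemma 5.1 applies to ${\cal F}$. Let $K$ fix the $e_i$ on both sides, and put
$$e=\sum_i\int_{\tilde H}\langle\tilde\omega(h)u_i,u'_i\rangle\,e_K*\delta_h*e_i\,dh.$$
This converges in ${\cal C}(\tilde G)$, as in 5.2. If the frame at $\pi$ is $B=\sum\langle\cdot,w'_j\rangle w_j$, then $\tr\,\tilde\pi(e)=\sum\alpha(\theta w_j,w'_j)$. This is the trace of $B\alpha\circ\theta$, hence the trace of $\theta$ on $\M(\pi)$.

Since $\Theta_f$ is invariant,
$$\Theta_f(e)=\sum_i\int_{\tilde H}\int_G(f^g,\delta_h*e_i)\langle\tilde\omega(h)u_i,u'_i\rangle\,dg\,dh.$$
By 4.1 and 4.2 the double integral converges absolutely. Write $g=h_2x$ with $x\in H\backslash G$, and $h=h_2\theta h_1$ with $h_1,h_2\in H$. Put $f_x(g)=f^x(\theta g)$. We obtain the integral over $x$ of
$$(1)\qquad\sum_i\int_{H\times H}(f_x,\delta_{h_1}*e_i*\delta_{h_2})\,\langle\tilde\omega(h_2\theta h_1)u_i,u'_i\rangle\,dh_1\,dh_2.$$
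It remains to show that (1) equals $\tr\,\tilde\omega(f^x|_{\tilde H})$.

Fix $x$. Let $u$ run over an orthonormal basis of the vectors of $\omega$ fixed by a small open subgroup of $H$, and put $u'=\tilde\omega(\theta)^{-1}u$. Then (1) is the sum over $u$ of the left side of
$$\sum_i\iint(f_x,\delta_{h_1}*e_i*\delta_{h_2})\langle\omega(h_1)u_i,u'\rangle\langle\omega(h_2)u,u'_i\rangle=\int_Hf_x(h)\langle\omega(h)u,u'\rangle dh,$$
and the trace is the sum over $u$ of the right side. Replace $f_x$ by a coefficient $\langle\pi(\cdot)v,v'\rangle$, with $\pi$ in ${\cal F}$. The two sides become $\alpha(B\alpha(v\otimes u),v'\otimes u')$ and $\alpha(v\otimes u,v'\otimes u')$. They are equal because $B$ is a frame. By the Plancherel formula, $f_x$ is an integral of such coefficients, uniformly bounded by a multiple of $\Xi$. Lemma 4.2 justifies the interchange of integrals. $\square$

\section{The branching law}

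\subsection{A rigidity lemma}

\stmt{Lemma}{Let $u$ be a moderate and singular function on $\Phi(U)$. If $u$ vanishes on the non-discrete parameters, then $u=0$.}

Proof. By 2.1(2), $u(S)$ depends only on the restriction of $S$ to the regular elliptic set. For discrete $\phi$, there is $S\in{\cal Q}(U)$ with the same restriction as $S_\phi$, and then $u(S)=u(\phi)$. So it suffices to show that $u(S)=0$ for all $S$.

For an elliptic class $x$, let $n(x)=\dim\fz$. This is the number of distinct eigenvalues of $x$ other than $\pm1$. Near $x$ we have $n(xe^X)\geq n(x)$, with equality exactly when the semisimple element $X$ lies in $\fz$. So the set ${\cal Z}_r$ of elliptic classes with $n(x)\leq r$ is compact. We prove by descending induction on $r$:

$(*)_r$\quad $u(S)=0$ if $S$ vanishes in a neighbourhood of ${\cal Z}_r$.

This is clear for $r=N$, and $(*)_{-1}$ is what we want. Assume $(*)_r$, and let $S$ vanish near ${\cal Z}_{r-1}$. Use a partition of unity and the local expansions of $S$. Up to terms covered by $(*)_r$, $S$ is a sum of functions
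$$S_t(xe^{Z+X})=\beta(Z)\,j(X)\,{\bf 1}_{{\cal V}}(t^{-1}X).$$
Here $n(x)=r$, and ${\cal V}$ is a stable open and closed neighbourhood of $0$ in $\fn$, compact modulo conjugation. The function $j$ is a stable combination of Fourier transforms of nilpotent orbits of a given dimension $2k\leq2d(x)$. By $(*)_r$, the number $u(S_t)$ does not depend on the small square $t$.

Since $j$ is homogeneous of degree $-k$, we have $S_t=|t|^{-k}[\beta,j{\bf 1}_{\cal V},t]$. If $k<d(x)$, moderation gives $u(S_t)\to0$, hence $u(S_t)=0$.

If $k=d(x)>0$, then $j$ is invariant under the adjoint group, which permutes the regular nilpotent orbits transitively. So $j$ is a multiple of the transform of their sum. It is induced from a Borel subalgebra and vanishes on regular elliptic elements. Again $u(S_t)=0$.

If $d(x)=0$, the class $x$ is regular, and $u(S_t)=0$ because $u$ is singular. $\square$

\subsection{Root numbers}

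\stmt{Proposition}{Let $\chi',\chi''$ be conjugate-dual characters of $E^\times$.

(i) The function $\phi\mapsto\epsilon(\phi\otimes\chi')\epsilon(\wedge^2\phi\otimes\chi'')$ on $\Phi(U_N)$ is moderate.

(ii) The function $u(\phi)=\epsilon(\wedge^2\phi\otimes\chi'')$ is moderate, and it is singular if $N\geq2$.}

Proof. Choose $\chi$ corresponding to $\chi',\chi''$ as in 5.5. Let $S=[\beta,R,t]^I$ be supported near $x$, with $I=\{\lambda_0\}$. Near each of the finitely many twisted classes of norm $x$, the function $S\circ{\cal N}$ is $\beta(2Z)R(2t^{-1}X)$. By 1.2 it equals $\Theta_f$, where $f$ is a sum of lifts of functions of the form in Proposition 3.2(ii). By 2.1(4) and 6.1, we have $\Gamma_\chi(S)=J(f)$. Proposition 3.2 and 2.3(2) show that $\Gamma_\chi$ is moderate. By 5.5, the function in (i) is a linear combination of $\Gamma_\chi$ and $\zeta_\phi(-1)\Gamma_\chi$. This proves (i).

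For $c\in F$, choose a character $\nu_c$ of $E^\times$, trivial on $F^\times$ and on $\delta$, such that $\nu_c(e^X)=\psi(cX/\delta)$ on a fixed neighbourhood of $0$ in $\delta F$. Let $\Gamma_c$ be the function attached to $(\chi_1\nu_c,\chi_2\nu_c^{-1})$. The character $\chi''$ is unchanged. Fix finitely many components of $\Phi(U_N)$ and take $|c|$ large. By Deligne's stability theorem ([D] 4.16), on these components
$$\epsilon(\phi\otimes\chi'\nu_c^{\pm1})=\epsilon(\chi'\nu_c^{\pm1})^N\det\phi(\pm c/2\delta^2)^{-1}.$$
The last factor is $1$, since $\det\phi$ is trivial on $F^\times$. So by 5.5, for each $S$ and $|c|$ large,
$$(1)\qquad |u(S)|\leq|\Gamma_c(S)|+|\Gamma_c(S^-)|,\qquad\text{where }S^-(g)=S(-g).$$

We compute $\Gamma_c([\beta,R,t]^I)$ by 3.2. For $|c|$ large, the integral over $\fz^I$ is zero unless $\ell$ vanishes on $\fz^I$. That happens exactly when $a_\lambda=b_\lambda$ for all $\lambda\neq\lambda_0$. For such $y=h\theta$, the determinants of the two components of $y^2$ agree up to sign, so $\nu_c(\det h_1/\det h_2)=1$. Hence $\kappa(y)$ does not depend on $c$. Moreover all the $a_\lambda,b_\lambda$ are determined by $x$, so these $y$ share the same exponent $d^+\geq d(x)$. We get, for $|c|$ large,
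$$(2)\qquad\Gamma_c([\beta,R,t]^I)=\Big(\int\beta\Big)|t|^{d^+}j_R(ct),$$
where the function $j_R$ depends neither on $\beta$ nor on $t$. Fix one pair $(\beta,t)$ with $\int\beta\neq0$. Since $|\Gamma_c|=1$ on $\Phi(U_N)$, the left side of (2) is bounded in $c$. So $j_R$ is bounded at infinity.

Thus $\limsup_{|c|\to\infty}|\Gamma_c([\beta,R,t]^I)|\ll\|\beta\|_1|t|^{d(x)}$. As in 2.3(2), the same bound holds for $I=\{\pm1\}$. By (1), $u$ is moderate.

If $x$ is regular and $N\geq2$, then $x$ has a simple eigenvalue other than $\lambda_0$. No $y$ survives, and (2) is zero. The same holds for $-x$. By (1), $u$ is singular. $\square$

\subsection{Multiplicities}

Let $m(\phi)$ be the sum in part (i) of the theorem. For $(\phi',\phi'')\in\Phi(U_{N'}\times U_{N''})$ and $\phi=\phi'\oplus\phi''$, put
$$m^\natural(\phi',\phi'')=\sum_{V_1,V_2}\sg(V_\natural)\sum_{\pi\in\Pi_\phi(V)}\eta_\pi(z_{\phi'})\,m_{V_1,V_2}(\pi).$$
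We allow $N'=0$. By 2.1(1) and 5.3, both functions are locally constant.

\stmt{Proposition}{The functions $m$ and $m^\natural$ are moderate. The first is singular if $N\geq2$, and the second is singular if $N''\geq2$.}

Proof. Let $S$ be supported near an elliptic class $x$. By 1.2, the quasi-character $\dsc(V)^{N-1}\mathrm{Tr}_V(S)$ equals $\Theta_f$ for a sum $f$ of lifts. By 2.1(3), 6.1 and 3.2,
$$(1)\qquad m^\natural(S)=\sum_{V_1,V_2,y}\sg(V_\natural)\,\dsc(V)^{N-1}D^H(y)\kappa(y)J_{y,0}(\xi_y),$$
where $\Theta_{\xi_y}(X)=\mathrm{Tr}_V(S)(ye^X)$. The formula for $m(S)$ is the same, with $N'=0$ and without $\sg(V_\natural)$.

Take $S=[\beta,R,t]^I$ with $I=\{1\}$. By 2.1(5), near $y$ we have
$$\mathrm{Tr}_V(S)(ye^{Z+X})=|t|^{d(x)-d(y)}\beta(Z)R_y(t^{-1}X),$$
where the quasi-character $R_y$ depends neither on $\beta$ nor on $t$. By 3.2(ii), each term of (1) is $\ll\|\beta\|_1|t|^{d(x)}$. So both functions are moderate.

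Now let $x$ be regular in $U$. Let $\lambda$ be an eigenvalue of $x''$ which is not an eigenvalue of $x'$. For a triple $(V_1,V_2,y)$, the $\lambda$-eigenspace is a hermitian line over $E_\lambda$, contained in $V_i$ for one $i$. Assume $\lambda\neq1$ if $i=1$. Multiply the form on this line by a non-norm of $F_\lambda^\times$. This is an involution on the triples. It changes neither $(G_y,H_y,W_y)$ nor $D^H(y)$. By 2.1(5) we may keep the same $\xi_y$. It changes the signs of $\sg(V_i)$ and of $\dsc(V)$. By 2.5(2), it changes the sign of $\kappa(y)$ exactly when $i=1$. So the terms are multiplied by the following signs.
$$\begin{array}{c|cc|cc}
&\multicolumn{2}{c|}{N\text{ even}}&\multicolumn{2}{c}{N\text{ odd}}\\
&i=1&i=2&i=1&i=2\\ \hline
m&+&-&-&+\\
m^\natural&-&-&-&-
\end{array}$$

For $m$, group the terms according to the characteristic polynomials of $y$ on $V_1$ and $V_2$. If $N$ is even, use any eigenvalue occurring in $V_2$. If $N$ is odd, then $n_1\geq2$, and we use an eigenvalue $\lambda\neq1$ occurring in $V_1$. Each group sums to zero, so $m(S)=0$.

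For $m^\natural$, the table shows:

(2) $m^\natural$ vanishes near $x$ if $x''$ has an eigenvalue $\lambda\neq1$ which is not an eigenvalue of $x'$.

In the remaining case, since $N''\geq2$, the classes $x'$ and $x''$ share an eigenvalue $\lambda\neq1$. Near $x$, $m^\natural$ is a distribution on the abelian algebra $\fu_x$. By (2), it is supported where the coordinate $w=X'_\lambda-X''_\lambda$ vanishes. Let $S_t=S_0\cdot R(w/t)$, where $S_0$ is a function of the other coordinates and $t\in F_\lambda^\times$ is small. Then $m^\natural(S_t)$ does not depend on $t$.

On the other hand, $\fg_y$ has a factor $\mathfrak{su}(2)$ over $F_\lambda$, which acts trivially on $W_y$. By 2.1(5), the transfer of $S_t$ depends on $t$ through a dilation of this factor and the scalar $\sgn_\lambda(t)|t|_{F_\lambda}^{-1}$. The intersection of this factor with $\fh_y$ has dimension $1$ or $3$ over $F_\lambda$. So (1) gives
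$$m^\natural(S_t)=\sgn_\lambda(t)\big(c_1+c_2|t|_{F_\lambda}^2\big).$$
A constant function of this form is zero. $\square$

\subsection{The theta correspondence}

Let $W$ be the split skew-hermitian space of dimension $N$ if $N$ is even. If $N$ is odd, let it be the sum of a split space and the line $\langle\delta\rangle$. Restricted to $U(V)$, the Weil representation of $U(V)\times U(W)$ is $C_c^\infty(V^{n_2})$ in the first case and $C_c^\infty(V^{n_2})\otimes\omega_V$ in the second. We use the following results of [GI] section 4, for tempered $\pi$.

(1) $\pi$ is a quotient of this representation if and only if $\dsc(V)=c_N\,\epsilon(\phi\otimes\mu_N^{-1})$.

(2) For $N$ even, the nonzero full lifts are irreducible. They give a bijection from the $\pi$ in (1), on the two groups $U(V)$ together, onto the packet of $\phi$ on $U(W)$. If $\sigma$ is the lift of $\pi$, then $\eta_\sigma(z_{\phi'})=(c'_N)^{\dim\phi'}\epsilon(\phi')\eta_\pi(z_{\phi'})$.

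The signs $c_N,c'_N$ depend only on the normalizations.

Suppose $m_{V_1,V_2}(\pi)\neq0$. Consider the tuples in $V^{n_2}$ whose Gram matrix is that of $V_1$ if $N$ is even, and that of $-V_2$ if $N$ is odd. They form a closed orbit. Restriction to it gives the quotient $\mathrm{ind}_{U(V_2)}^{U(V)}{\bf 1}$, resp. $\mathrm{ind}_{U(V_1)}^{U(V)}\omega_V$. Since $\pi$ and $\omega_{V_1}$ are unitary, Frobenius reciprocity shows that this quotient maps onto $\pi$. So:

(3) if $m_{V_1,V_2}(\pi)\neq0$, then $\dsc(V)=c_N\,\epsilon(\phi\otimes\mu_N^{-1})$; if moreover $N$ is even, the lift of $\pi$ has a nonzero $(N_S,\psi_{V_1})$-equivariant linear form.

\subsection{Beginning of the proof: non-discrete parameters}

We prove the theorem by induction on $N$. It is trivial for $N=0$, and for $N=1$ it is 2.4(1). Let $N\geq2$. In even dimensions we use Whittaker data compatible with a fixed one on $U_2$. Put
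$$\epsilon_1(\phi)=\epsilon(\phi\otimes\mu_N^{-1}),\qquad\epsilon_2(\phi)=\epsilon(\wedge^2\phi\otimes\mu^{-1}).$$
We use the same notation for summands of $\phi$, keeping $\mu_N$ fixed.

Let $\phi=\tau\oplus\phi_0\oplus\bar\tau^\vee$, with $\tau$ irreducible. Then
$$\epsilon_1(\phi)=\epsilon_1(\phi_0),\qquad\epsilon_2(\phi)=\epsilon_2(\phi_0)\,\epsilon(\tau\otimes\bar\tau^\vee\otimes\mu^{-1}).$$
Combine 2.1(1), 2.4(1), 5.3(1) and the theorem for $\phi_0$. We obtain (i) and (ii) for $\phi$. We also obtain (iii) whenever $\tau\oplus\bar\tau^\vee$ is contained in $\phi'$ or in $\phi''$, since $z_{\phi'}$ then comes from $A_{\phi_0}$. Now
$$(1)\qquad\epsilon_2(\phi'\oplus\phi'')=\epsilon_2(\phi')\,\epsilon_2(\phi'')\,\epsilon(\phi'\otimes\phi''\otimes\mu^{-1}).$$
So the identities
$$(2)\qquad m(\phi)=1,\qquad m^\natural(\phi',\phi'')=\epsilon_1(\phi')\epsilon_2(\phi')\,\epsilon_2(\phi'')$$
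hold on the non-discrete parameters of $U_N$ and of $U_{N'}\times U_{N''}$ respectively. Comparison with 7.4(3) also shows that $c_N=1$.

\subsection{The elliptic case}

By 2.3(4) and 7.3, the function $m-1$ is moderate and singular. By 7.1 it is zero. This is (i).

Let $N''\geq2$. By 7.2 and 2.3(3), the right side of the second identity in 7.5(2) is moderate and singular. By 7.3, so is the left side. By 7.1, the identity holds for all $(\phi',\phi'')$. In terms of the distinguished triple of $\phi$, it says:
$$(1)\qquad\sg(V_\natural)\,\eta_\pi(z_{\phi'})=\epsilon_1(\phi')\epsilon_2(\phi')\epsilon_2(\phi'')\qquad\text{if }\dim\phi''\geq2.$$
Taking $\phi'=0$ gives the first formula of (ii). The second is 7.4(3). Then (1) and 7.5(1) give (iii) when $\dim\phi''\geq2$. Since $\eta_\pi(z_{\phi'})\eta_\pi(z_{\phi''})=\dsc(V)=\epsilon_1(\phi)$, we also get (iii) when $\dim\phi'\geq2$.

There remains the case $N=2$ with $\dim\phi'=\dim\phi''=1$. By 7.4(3), the lift $\sigma$ of $\pi$ is generic for $\psi_{V_1}$. Changing the Whittaker datum multiplies every label by $z_{\phi'}\mapsto(-1)^{\dim\phi'}$. So $\eta_\sigma(z_{\phi'})$ is a fixed sign times $\sg(V_1)$. By 7.4(2) and (ii),
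$$\eta_\pi(z_{\phi'})=c_0\,\epsilon(\phi')\,\epsilon(\phi'\otimes\phi''\otimes\mu^{-1}),$$
where the sign $c_0$ does not depend on $\phi$. We fix the Whittaker datum of $U_2$ for which $c_0=1$. This proves the theorem. $\square$

\subsection{Proof of the corollary}

Let $N=2n$, and let $X$ be a maximal isotropic subspace of $W$. Realize the Weil representation on $C_c^\infty(\Hom_E(X,V))$, with $GL(X)$ acting by precomposition. This differs from the convention of [GI] by a duality involution. So 7.4(2) holds, for a suitable $c'_N$, for the bijection $\pi\mapsto\sigma$ in which $\pi^\vee\otimes\sigma$ is the maximal $\pi^\vee$-isotypic quotient.

The $(N_S,\psi_Y)$-coinvariants of the Weil representation are the functions on the set of isometric embeddings of $Y$ in $V$. Write $V=V_1\oplus(-V_2)$ with $V_1\simeq Y$. This set is the quotient of $U(V)\times U(Y)$ by $U(V_1)\times U(V_2)$. By Frobenius reciprocity, as in [CG],
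$$\Hom_{U(Y)N_S}(\sigma,\omega_Y\otimes\psi_Y)\simeq\Hom_{U(V_1)\times U(V_2)}(\pi,\omega_{V_1}\otimes{\bf 1}).$$
The corollary now follows from the theorem. The factor $\epsilon(\phi')$ of 7.4(2) cancels the one in (iii), and the choice of the Whittaker datum of $U(W)$ removes $c'_N$. $\square$

\bigskip

{\bf Bibliography}

\bigskip

[A] J. Arthur: {\it On local character relations}, Selecta Math. 2 (1996)

[AGIKMS] H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'{\i}nguez, S. W. Shin: {\it Local intertwining relations and co-tempered $A$-packets of classical groups}, arXiv:2410.13504

[BF] D. Bump, S. Friedberg: {\it The exterior square automorphic $L$-functions on $GL(n)$}, in Festschrift in honor of I. I. Piatetski-Shapiro, part II (1990)

[BO] Y. Benoist, H. Oh: {\it Polar decomposition for $p$-adic symmetric spaces}, Int. Math. Res. Notices (2007)

[BP1] R. Beuzart-Plessis: {\it Endoscopie et conjecture locale raffin\'ee de Gan-Gross-Prasad pour les groupes unitaires}, Compositio Math. 151 (2015)

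[BP2] R. Beuzart-Plessis: {\it A local trace formula for the Gan-Gross-Prasad conjecture for unitary groups: the archimedean case}, Ast\'erisque 418 (2020); the results quoted are proved there for $p$-adic fields as well

[BPW] R. Beuzart-Plessis, C. Wan: {\it A local twisted trace formula for Whittaker induction of coregular symmetric pairs: the geometric side}, preprint

[BZSV] D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh: {\it Relative Langlands duality}, arXiv:2409.04677

[C] A. Caraiani: {\it Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012)

[CG] R. Chen, W. T. Gan: {\it Unitary Friedberg-Jacquet periods}, arXiv:2108.04064

[D] P. Deligne: {\it Les constantes des \'equations fonctionnelles des fonctions $L$}, Springer LN 349 (1973)

[GGP1] W. T. Gan, B. Gross, D. Prasad: {\it Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012)

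[GGP2] W. T. Gan, B. Gross, D. Prasad: {\it Twisted GGP problems and conjectures}, arXiv:2204.10108

[GI] W. T. Gan, A. Ichino: {\it The Gross-Prasad conjecture and local theta correspondence}, Invent. Math. 206 (2016)

[KMSW] T. Kaletha, A. M\'{\i}nguez, S. W. Shin, P.-J. White: {\it Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731

[KT] S. Kato, K. Takano: {\it Subrepresentation theorem for $p$-adic symmetric spaces}, Int. Math. Res. Notices (2008)

[L1] N. H. Le: {\it The local twisted Gan-Gross-Prasad conjecture for $GL(V)/U(V)$}, arXiv:2504.21002

[L2] N. H. Le: {\it The local twisted Gan-Gross-Prasad conjecture for $U(V_K)/U(V)$}, arXiv:2511.01301

[LS] R. Langlands, D. Shelstad: {\it Descent for transfer factors}, in The Grothendieck Festschrift II (1990)

[LXZ] S. Leslie, J. Xiao, W. Zhang: {\it Unitary Friedberg-Jacquet periods and their twists: relative trace formulas}, arXiv:2503.09664

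[Ma] N. Matringe: {\it On the local Bump-Friedberg $L$-function}, arXiv:1301.0350

[Mo] C. P. Mok: {\it Endoscopic classification of representations of quasi-split unitary groups}, Mem. AMS 235 (2015)

[R] F. Rodier: {\it Mod\`ele de Whittaker et caract\`eres de repr\'esentations}, Springer LN 466

[S] D. She: {\it Local Langlands correspondence for the twisted exterior and symmetric square $\epsilon$-factors of $GL_n$}, arXiv:1910.02525

[SV] Y. Sakellaridis, A. Venkatesh: {\it Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017)

[T] T. Thomas: {\it The character of the Weil representation}, J. London Math. Soc. 77 (2008)

[W1] J.-L. Waldspurger: {\it La formule de Plancherel pour les groupes $p$-adiques d'apr\`es Harish-Chandra}, J. Inst. Math. Jussieu 2 (2003)

[W2] J.-L. Waldspurger: {\it Une formule int\'egrale reli\'ee \`a la conjecture locale de Gross-Prasad}, Compositio Math. 146 (2010)

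[W3] J.-L. Waldspurger: {\it Calcul d'une valeur d'un facteur $\epsilon$ par une formule int\'egrale}, Ast\'erisque 347 (2012)

[W4] J.-L. Waldspurger: {\it La conjecture locale de Gross-Prasad pour les repr\'esentations temp\'er\'ees des groupes sp\'eciaux orthogonaux}, Ast\'erisque 347 (2012)

[W5] J.-L. Waldspurger: {\it Le lemme fondamental implique le transfert}, Compositio Math. 105 (1997)

[WZ] C. Wan, L. Zhang: {\it Multiplicities for strongly tempered spherical varieties}, preprint

[X] {\it On local Bump-Friedberg integrals}, arXiv:2612.07014

\end{document}
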